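\documentclass[a4paper]{article}
\usepackage{enumerate,a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lab}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Formulas with short resolution proofs that need linear space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
It is shown that there are explicit 6-CNF formulas of size $n$ that have resolution refutations of
length $n^{1+o(1)}$ and width $o(\log n)$, but for which every resolution refutation needs clause space
$\Omega(n)$. Since space $O(n)$ suffices for all unsatisfiable formulas of size $n$, formulas with almost
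linear proofs can have worst-case space complexity. The best previous lower bound for formulas with
refutations of polynomial length was the bound $\Omega\big(\frac{n}{\log n}\big)$ of Ben-Sasson and
Nordstr\"om from 2008. It was obtained for pebbling formulas, and for these it cannot be improved.
Our formulas instead encode a local search problem on a graph of bounded degree, using probabilistically
checkable proofs of proximity. They also need depth $\Omega(n)$ and tree-like length $2^{\Omega(n)}$.
\end{abstract}

\section{Introduction}

\noindent
{\bf Length and space in resolution.}
{\em Resolution} is the proof system behind most SAT solvers. The {\em length} of a refutation is its number of
clauses, and its {\em width} is the size of its largest clause. Its {\em (clause) space} is the number of
clauses that have to be kept in memory at the same time when the refutation is verified \cite{ABRW02,ET01}.
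Every unsatisfiable $k$-CNF formula of size $n$ can be refuted in length $2^{O(n)}$ and space $O(n)$
\cite{ET01}. Both bounds are attained, for instance by random formulas \cite{BG03,BW01}. A basic question is
whether formulas that are easy with respect to length must also be easy with respect to space; see
\cite{Nor13} for a survey. Two main methods for proving space lower bounds are available:
\begin{enumerate}[(a)]
\item For $k$-CNF formulas, the minimal space is at least the minimal width, up to an additive constant
\cite{AD08}. This accounts for the classical linear lower bounds. However, a formula with a refutation of
length $L$ also has one of width $O(\sqrt{n \log L})$ \cite{BW01}.\footnote{All logarithms are to the base two.}
For formulas with refutations of polynomial length, the method therefore stops at $O(\sqrt{n \log n})$.
\item One can encode a pebble game on a directed acyclic graph. The resulting formulas have refutations of length
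$O(n)$ and width $O(1)$. For suitable graphs, space lower bounds of $\Omega(\log n)$ \cite{Nor09},
$\Omega(\sqrt n)$ \cite{NH13}, and finally $\Omega\big(\frac{n}{\log n}\big)$ \cite{BN08,BN11} were shown.
This method stops as well: by the pebbling theorem of Hopcroft, Paul, and Valiant \cite{HPV77}, a refutation of
length $L$ can be turned into one of space $O\big(\frac{L}{\log L}\big)$.
\end{enumerate}
Thus the separation of Ben-Sasson and Nordstr\"om \cite{BN08} is optimal if space is measured against the length.
It leaves open whether a formula with a refutation of polynomial length can be as hard for space as any
formula of its size. To our knowledge, it was consistent with all known results that every such formula can be refuted in space
$O\big(\frac{n}{\log n}\big)$.

\medskip
\noindent
{\bf Linear space for easy formulas.}
In this paper, we answer this question. We construct 6-CNF formulas of size $n$ that need space $\Omega(n)$ and have a
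refutation of width $O(w)$ and length $n \cdot 2^{O(w)}$, where $w = (\log n)^{2/3} (\log\log n)^{O(1)}$
(Theorem~\ref{thm-main}). The space bound is optimal up to a constant factor. The length is optimal up to the factor
$n^{o(1)}$, and by (b) it cannot be reduced below $\Omega(n \log n)$. The construction has two steps.

In the first step (Section~\ref{sec-ordering}) we allow variables with many values. We take a graph with $N$ vertices
and bounded degree, give every vertex a list of possible labels from a linear order, and demand that every vertex has
a neighbor with a larger label. This is refuted by excluding the labels one by one, starting with the largest.
Every vertex takes part in this induction many times, which is how we escape from (b). We show that every refutation
has to look at $\Omega(N)$ vertices at the same time. With lists that contain all of $N^{O(1)}$ labels, the second step
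would only give refutations of superpolynomial length. Therefore we use a hierarchy of affine subspaces, which lets us describe
and compare labels with $m = o(\log N)$ bits and gates.

In the second step (Section~\ref{sec-clauses}) we replace every vertex by $O(m)$ Boolean variables and clauses. The
formula has size $O(Nm)$, so we must make sure that looking at a vertex costs space $\Omega(m)$. We verify the constraint of each
vertex by a probabilistically checkable proof of proximity, and we {\em allow} a small constant fraction of its tests
to fail. This does not affect soundness. But now anything that is seen in a small part of the variables can be
blamed on failed tests, and says nothing about the labels.

\medskip
\noindent
{\bf Tree-like resolution.}
Ben-Sasson, Impagliazzo, and Wigderson \cite{BIW04} found formulas of size $n$ with refutations of length $O(n)$ whose
tree-like refutations have length $2^{\Omega(n/\log n)}$. Our formulas need tree-like length $2^{\Omega(n)}$ and depth
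$\Omega(n)$, which are the largest possible values for formulas of size $n$ (Corollary~\ref{cor-tree}).

\medskip
\noindent
{\bf Related work.}
Trade-off results \cite{BBI16,BN11,BeN20} give space lower bounds, in part superlinear ones, for refutations that are
required to be short or narrow. Our lower bound holds for all refutations. Using variables many times in order to shrink a hard formula is
the idea of Razborov's hardness condensation \cite{Raz16}, which was applied to space in \cite{BeN20}. That
technique reduces the number of variables, whereas we also need few clauses.

Our first step is a variant of the graph ordering principle \cite{SBI04}. Its hierarchy and the nested time intervals in
its analysis follow the pattern of the pebbling lower bounds in \cite{GT78,PTC77}; compare also the depth-robust graphs of
\cite{EGS75}. Lemma~\ref{lemma-closure} is a form of Upfal's lemma on expanders with faults \cite{Upf94}, and routing through
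small expanders inside a network of constant degree also appears in \cite{BM25}. The second step relies on Dinur's
assignment tester \cite{Din07}, the degree reduction from \cite{Din07,PY91}, the on-line matchings of Feldman, Friedman,
and Pippenger \cite{FFP88} (similar matchings are used for space bounds in \cite{BG03}), and the substitution theorem
of Ben-Sasson and Nordstr\"om \cite{BN11}.

\section{Resolution and consistent formulas} \label{sec-resolution}

The {\em size} of a CNF formula $F$ is its number of literal occurrences. A {\em refutation} of $F$ is a sequence
$\mc C_0, \ldots, \mc C_T$ of sets of clauses, where $\mc C_0 = \emptyset$ and $\mc C_T$ contains the empty clause.
Each $\mc C_t$ results from $\mc C_{t-1}$ by adding a clause of $F$, by adding a resolvent or a weakening of clauses from
$\mc C_{t-1}$, or by erasing a clause. The length is the number of additions, the width is the largest size of a clause, and
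the space is $\max_t |\mc C_t|$. Weakening can be removed without increasing these measures. We will use the following form of
completeness: if a set of clauses implies a clause $C$, and $\ell$ variables are involved altogether, then $C$ can be derived in length
$2^{O(\ell)}$ and width $\ell$.

We say that $F$ is {\em $s$-consistent} if for every sequence $W_1, \ldots, W_T$ of sets of at most $s$ variables there are
assignments $\alpha_t : W_t \to \{0,1\}$ such that
\begin{itemize}
\item $\alpha_t$ and $\alpha_{t+1}$ agree on $W_t \cap W_{t+1}$, and
\item no $\alpha_t$ falsifies a clause of $F$.
\end{itemize}
Note that the whole sequence is known when the assignments are chosen.

Let $F^\oplus$ be obtained from $F$ by substituting for every variable the exclusive or of two new variables and expanding
each clause into a CNF. If $F$ is a 3-CNF formula, then $F^\oplus$ is a 6-CNF formula of size $O(|F|)$. The next lemma is a version
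of the substitution theorem from \cite{BN11}. We include the proof, since we use a different formulation.

\begin{lemma} \label{lemma-xor}
If the 3-CNF formula $F$ is $(2s+3)$-consistent, then $F^\oplus$ has no refutation of space at most $s$.
\end{lemma}

\begin{proof}
An assignment $z$ to the new variables induces an assignment $y$ to the old ones. Say that $y$ {\em fits} a set $\mc C$ of
clauses if it is induced by some $z$ that satisfies $\mc C$. Let $Y(\mc C)$ be the set of old variables for which at least one of the
two new variables occurs in $\mc C$.

Suppose that $|\mc C| \leq s$, and choose a maximal $\mc C' \subseteq \mc C$ with $|Y(\mc C')| \leq |\mc C'|$. By maximality and Hall's
theorem, the clauses $C \in \mc C \setminus \mc C'$ can be matched to distinct variables from $Y(\{C\}) \setminus Y(\mc C')$. One
of the two new variables can be used to satisfy $C$, and the other one to obtain the required parity. Hence $y$ fits $\mc C$ if and only if
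it fits $\mc C'$, and this depends only on the at most $s$ variables in $Y(\mc C')$.

Now let $\mc C_0, \ldots, \mc C_T$ be a refutation of space at most $s$, and let $Y_t$ be the set just defined for $\mc C_t$. Let
$W_t = Y_{t-1} \cup Y_t$. If step $t$ adds a clause from the expansion of $A \in F$, we also put the variables of $A$ into $W_t$.
Take assignments $\alpha_t$ for this sequence. By induction, every extension $y$ of $\alpha_t$ fits $\mc C_t$. Indeed, $y$ fits
$\mc C_{t-1}$, which is trivial for $t=1$ and otherwise holds because $y$ agrees with $\alpha_{t-1}$ on $Y_{t-1}$. The witness $z$ also satisfies $\mc C_t$, since
inferences are sound and $\alpha_t$ satisfies $A$. For $t = T$ this is a contradiction.
\end{proof}

\section{Expanders and assignment testers} \label{sec-tools}

Consider a symmetric stochastic matrix whose eigenvalues on the vectors with sum zero have absolute value at most $\lambda$. Let $\mu$ be
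the uniform distribution, and let $(u,v)$ be one step of the Markov chain with $u$ distributed according to $\mu$. For all sets $S, S'$ we have
the standard estimates
\begin{eqnarray}
\big| \Pr[u \in S, v \in S'] - \mu(S)\mu(S') \big| & \leq & \lambda \sqrt{\mu(S)\mu(S')}, \label{eq-mixing} \\
\Pr[u \in S, v \notin S] & \geq & (1-\lambda)\, \mu(S)\, (1-\mu(S)). \label{eq-cut}
\end{eqnarray}
There is a constant $d \geq 3$ such that for every $k \geq 1$ one can construct in polynomial time a $d$-regular multigraph with $k$
vertices (loops are allowed) whose random walk has $\lambda \leq 1/10$; see e.g.\ \cite[Chapter~21]{AB09}. We call it {\em the
expander} on $k$ vertices. By \eqref{eq-cut}, at least $0.45\, d\, |S|$ edges leave every set $S$ with $|S| \leq k/2$.

The {\em closure} $\cl(U)$ of a vertex set $U$ of the expander is obtained by starting with $U$ and adding, as long as possible, a new
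vertex that has more than $d/5$ edges into the current set.

\begin{lemma} \label{lemma-closure}
We have $|\cl(U)| \leq 20\,|U|$. Any two vertices outside of $\cl(U) \cup \cl(U')$ are connected by a path that avoids $\cl(U) \cup \cl(U')$.
\end{lemma}

\begin{proof}
The bound is clear if $U = \emptyset$ or $|U| > k/20$. Otherwise, suppose that the process reaches a set $S$ of size $2|U|$. Then more than
$d|U|/5$ edges connect distinct vertices of $S$, so $\Pr[u,v \in S] > \mu(S)/5$. Since $\mu(S) \leq 1/10$, this contradicts \eqref{eq-mixing}.

If the complement of $\cl(U) \cup \cl(U')$ were disconnected, a smallest component $S$ would have $|S| \leq k/2$, and at most
$0.4\,d\,|S|$ edges would leave it. This contradicts \eqref{eq-cut}.
\end{proof}

In the {\em matching game} on a bipartite graph, left vertices arrive and depart one at a time, possibly repeatedly. An arriving vertex must be
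matched to a free neighbor, which it occupies until it departs. The strategy in the following proof is from \cite{FFP88}.

\begin{lemma} \label{lemma-matching}
Fix a constant $g$. For $k \geq 8$ and any set of at most $gk$ left vertices, one can construct in polynomial time a bipartite graph of
bounded degree with $k$ right vertices, in which the matching game can be played forever if at most $k/8$ left vertices are present at any time.
\end{lemma}

\begin{proof}
Take a constant power of the expander on $k$ vertices with $4\lambda^2 \leq 1/(2g)$. By \eqref{eq-mixing}, every set $S$ has at least
$\min\{k/2, 2g|S|\}$ neighbors in this graph. Assign at most $g$ left vertices to each of its vertices $h$, and join them to the neighbors of $h$.
Let $\ell = \lfloor k/8 \rfloor$. Then every set $X$ of at most $2\ell$ left vertices has at least $2|X|$ neighbors.

We maintain that every set $X$ of at most $2\ell$ unmatched left vertices has at least $|X|$ free neighbors. A departure preserves this, because
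the departing vertex frees one of its neighbors. Call $X$ {\em tight} if equality holds. A tight set satisfies $2|X| - \ell \leq |X|$, that is, $|X| \leq \ell$.
Since the number of free neighbors is submodular, the union of two tight sets is tight. When $i$ arrives, let $X$ be the union of all tight sets that do not contain $i$.
The invariant for $X \cup \{i\}$ gives a free neighbor of $i$ that is not adjacent to $X$. Matching $i$ to this neighbor preserves the invariant.
\end{proof}

We need three further results from the literature. Two $b$-bit numbers can be multiplied by a Boolean circuit of size $b \cdot \polylog(b)$ \cite{SS71}.
There are systematic binary codes of constant rate and constant relative distance that have encoding circuits of linear size \cite{Spi96}. These circuits can be constructed
in polynomial time. Finally, there are short proofs of proximity, also known as assignment testers \cite{DR06}. The following theorem was proved by Dinur, building
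on \cite{BS08}.\footnote{In \cite{Din07}, the auxiliary variables range over an alphabet of constant size. We write them in binary.}

\begin{theorem}[\cite{Din07}] \label{thm-tester}
There are constants $c_0, \eta_0 > 0$ and a polynomial time algorithm that transforms a Boolean circuit $C$ of size $s$ with inputs $x$ into a nonempty list of at most
$s \cdot \polylog(s)$ constraints. Each of them reads at most $c_0$ bits of $x$ and of a tuple $y$ of auxiliary Boolean variables, and the following holds:
\begin{itemize}
\item If $C$ accepts $x$, then all constraints are satisfied for some $y$.
\item If $x$ has relative Hamming distance at least $\xi$ from every input accepted by $C$, then for every $y$ at least a fraction $\eta_0 \xi$ of the constraints is violated.
\end{itemize}
\end{theorem}

\section{Constructing a hard ordering problem} \label{sec-ordering}

An {\em ordering problem} consists of a graph $G$ with vertex set $V$ and, for every $v \in V$, a finite nonempty list $R_v$ of {\em labels} from a common linear order. One has to
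choose a label from every list. The {\em constraint at $v$} says that some neighbor of $v$ has a strictly larger label than $v$. Clearly, there is no solution.
We write $\Gamma[v]$ for the set consisting of $v$ and its neighbors.

A {\em schedule} is a sequence $U_0, \ldots, U_T$ of subsets of $V$ with $U_0 = U_T = \emptyset$. A {\em stay} of $v$ is a maximal interval of times $t$ with $v \in U_t$.
The ordering problem is {\em $s$-consistent} if for every schedule whose sets have size at most $s$, one can give every stay of every vertex $v$ a label from $R_v$ such that the
constraint at $v$ holds at all times $t$ with $\Gamma[v] \subseteq U_t$. In this section we construct an $\Omega(|V|)$-consistent ordering problem of bounded degree whose constraints have small circuits.

\subsection{The graph and the labels} \label{sec-graph}

Let $r$ be a sufficiently large integer, and let $p$ be the least prime above $2^{r^2}$. No constant in the rest of the paper depends on $r$. We set
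$$
\delta = 10^{-3}, \quad \theta = 10^{-7}, \quad K = (10^7+1)\, r, \quad M = K^r p, \quad I = (2r+6) M .
$$
Note that $r/(K-r) = \theta$ and $K < p$. We identify $\F_p$ with $\{0, \ldots, p-1\}$.

A {\em block} of {\em depth} $j$, where $0 \leq j \leq r$, is a sequence $B = (a_1, c_1, \ldots, a_j, c_j)$ with pairwise distinct {\em arguments}
$a_i \in \{1, \ldots, K\}$ and with values $c_i \in \F_p$. The blocks form a tree, in which the children of $B$ are the blocks $(B,a,c)$. Let $V$ be the set of its leaves, that is, of blocks of depth $r$. We have
$$
N := |V| = K(K-1) \cdots (K-r+1)\, p^r = 2^{\Theta(r^3)} .
$$
Let $V(B)$ be the set of leaves below $B$, and let $\mu_B$ be the uniform distribution on $V(B)$. Let $P(B)$ be the set of polynomials $f \in \F_p[X]$ of degree less than $r$ with $f(a_i) = c_i$ for $1 \leq i \leq j$.
For a leaf $v$, this set contains a single polynomial $f_v$. A leaf is determined by its polynomial and its arguments. If $v$ is uniform in $V(B)$, then $f_v$ is uniform in $P(B)$ and independent of the arguments of $v$.

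We partition $V$ into {\em clouds} in two ways. A {\em point cloud} consists of all leaves with the same polynomial. A {\em line cloud} is a set $V(B)$, where $B$ has depth $r-1$.
The polynomials of a line cloud form a line with direction $\prod_{i<r} (X-a_i)$. Every cloud has at most $M$ elements. We put a copy of the expander on every cloud. The graph $G$ is the union of these copies, without loops and
multiple edges. Its degree is at most $\Delta := 2d$.

The diameter of $G$ is at most $I$. To see this, write $f_u - f_v$ as a linear combination of the $r$ Lagrange polynomials for the arguments $1, \ldots, r$. Each of them is a direction of line clouds. So one gets from $v$ to $u$
through at most $r$ line clouds and $r+1$ point clouds.

Labels are finite sequences of integers. They are ordered lexicographically, where a proper prefix is smaller. The list $R_v$ consists of all sequences $(i)$ and all sequences
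\begin{equation} \label{eq-label}
\big(a_1, f_v(a_1), \ldots, a_{j-1}, f_v(a_{j-1}), a_j, f_v(a_j) + e, i\big),
\end{equation}
where $1 \leq j \leq r$, $a_1, \ldots, a_j \in \{1, \ldots, K\}$, $|e| < p$, and $|i| \leq I$. The {\em offset} $e$ is added in $\mathbb{Z}$, and the $a_\ell$ need not be the arguments of $v$.
For a block $B$ we write $\lab{B}{i}$ for the sequence $B$ followed by $i$. We will use two properties of the labels:
\begin{enumerate}[(L1)]
\item If $B'$ is a child of $B$ and $f_v \in P(B)$, then $\lab{B'}{i} \in R_v$ for all $|i| \leq I$.
\item If $B_1 < B_2$ are children of $B$, then $\lab{B}{0} < \lab{B_1}{i} < \lab{B_2}{i'} < \lab{B}{K+1}$ for all $i, i'$.
\end{enumerate}

For a given $v$, we {\em describe} the label \eqref{eq-label} by $j, a_1, \ldots, a_j, e, i$, and the label $(i)$ by $j = 0$ and $i$. This takes $O(r^2)$ bits. The polynomial $f_v$, which has $\Theta(r^3)$ bits, is not part of the description.
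It is not needed for comparisons either:

\begin{lemma} \label{lemma-circuit}
For every edge $\{u,v\}$ of $G$ one can construct in polynomial time a circuit of size $r^2 \cdot \polylog(r)$ that compares a label from $R_u$ with a label from $R_v$, given their descriptions.
\end{lemma}

\begin{proof}
Since $u$ and $v$ lie in a common cloud, we have $f_u - f_v \equiv \zeta \cdot g \pmod p$, where $0 \leq \zeta < p$ and $g \in \mathbb{Z}[X]$ is a product of $r-1$ factors $X - b$ with $1 \leq b \leq K$. Hence, for $1 \leq a \leq K$ the integer
$D(a) := f_u(a) - f_v(a)$ equals $\zeta \cdot g(a) - p \cdot g'(a)$, where $g(a)$ and $g'(a)$ are integers with $O(r \log r)$ bits. We build the $K$ pairs $(g(a), g'(a))$ into the circuit. Then one value $D(a)$ can be computed with one table
lookup and two multiplications of numbers with $O(r^2)$ bits. A second table with $K$ bits tells whether $D(a) = 0$, and we can afford $r$ lookups in this table.

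Let $j, a_1, \ldots, a_j$ and $j', a'_1, \ldots, a'_{j'}$ be taken from the two descriptions. If $j = 0$ or $j' = 0$, then the first entries and the lengths of the labels decide. Otherwise, we compute the least $\ell$ such that $a_\ell \neq a'_\ell$ or
$D(a_\ell) \neq 0$ or $\ell = \min\{j,j'\}$. The labels agree in their first $2\ell-2$ entries. If $a_\ell \neq a'_\ell$, we are done. If not, we compute the difference of the entries at position $2\ell$ from $D(a_\ell)$ and the offsets.
This difference can only be zero if $\ell = \min\{j,j'\}$. In that case one label ends at position $2\ell+1$, and the entries at this position and the lengths decide.
\end{proof}

\subsection{Random walks and good blocks} \label{sec-walks}

For a child $B'$ of $B$ let $V^+(B') = \{ v \in V(B) \mid f_v \in P(B') \}$. A {\em point step in $B$} moves from a leaf in $V(B)$ to a uniformly chosen leaf of $V(B)$ in the same point cloud. A {\em line step} moves to a uniformly chosen leaf in the
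same line cloud. If $B$ is not a leaf, both steps preserve $\mu_B$.

\begin{lemma} \label{lemma-walks}
Let $B'$ be a child of $B$.
\begin{enumerate}[(i)]
\item A point step in $B$, a line step, and another point step in $B$ form a symmetric Markov chain on $V(B)$ with $\lambda \leq \theta$.
\item Starting from $\mu_{B'}$, a point step in $B$ leads to the uniform distribution on $V^+(B')$. A subsequent line step leads to a distribution with statistical distance at most $\theta$ from $\mu_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B = (a_1, c_1, \ldots, a_j, c_j)$ and $Z = \prod_{i \leq j} (X - a_i)$. Then $P(B)$ is a coset of the space of all polynomials $Z \cdot g$ with $\deg g < r-j$.

For (i), note that both kinds of steps are orthogonal projections, so the chain is symmetric. It annihilates the functions that have average zero on the part of each point cloud that lies in $V(B)$. On functions of the polynomial, it acts as the walk on $P(B)$ that adds a
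uniform scalar multiple of $Z \cdot \prod_{j<i<r} (X - a_i)$, where $a_{j+1}, \ldots, a_{r-1}$ are random new arguments. The eigenfunctions of this walk are given by the characters. For the character that belongs to a linear functional
$\ell \neq 0$ on the polynomials of degree less than $r-j$, the eigenvalue is the probability that
$$
\ell\Big( \prod_{j<i<r} (X - a_i) \Big) = 0 .
$$
The left-hand side is a nontrivial linear combination of the elementary symmetric polynomials in $a_{j+1}, \ldots, a_{r-1}$, and hence a nonzero multilinear polynomial. We substitute the arguments one after the other. Each is uniform among at least
$K-r$ values, and at most one value turns a nonzero multilinear polynomial into zero. So the probability is at most $r/(K-r) = \theta$.

For (ii), let $B' = (B,a,c)$. After the point step, the polynomial is uniform in $P(B')$, and the arguments $a_{j+1}, \ldots, a_r$ are uniform and independent of it. After the line step, the arguments are still uniform. With probability at least $1-\theta$,
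none of $a_{j+1}, \ldots, a_{r-1}$ equals $a$. For every such choice of arguments, the direction of the line does not vanish at $a$, and therefore the new polynomial is uniform in $P(B)$.
\end{proof}

Let $D \subseteq V$. We write $\beta(A)$ for the fraction of $V(A)$ that belongs to $D$, and $\gamma(A)$ for the fraction of $V^+(A)$ that belongs to $D$. A block $B$ is {\em good} for $D$ if every block $A$ on the path from the root to $B$
(including both) satisfies $\beta(A) \leq \delta$ and, unless $A$ is the root, $\gamma(A) \leq 2\delta$. Otherwise $B$ is {\em bad}. All blocks below a bad block are bad.

\begin{lemma} \label{lemma-good}
If $|D| \leq \delta N/5$, then some leaf is good for $D$.
\end{lemma}

\begin{proof}
Let $B_0, \ldots, B_r$ be the path from the root to a uniformly chosen leaf. Given $B_j$, both $\beta(B_{j+1})$ and $\gamma(B_{j+1})$ have expectation $\beta(B_j)$. In particular, $\beta(B_0), \ldots, \beta(B_r)$ is a nonnegative martingale with expectation at most
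$\delta/5$. By the maximal inequality it exceeds $\delta$ with probability at most $1/5$. By Markov's inequality, $\gamma(B_r) > 2\delta$ has probability at most $1/10$.

Now fix $B = B_j$ with $j \leq r-2$. For $f \in P(B)$ let $h(f)$ be the fraction of the leaves $v \in V(B)$ with $f_v = f$ that belong to $D$. For uniform $f \in P(B)$ we have $\gamma(B,a,c) = \mathbb{E}[h \mid f(a) = c]$.
The values $f(a)$ at the $K-j$ unused arguments are pairwise independent, because $r - j \geq 2$. Hence the functions $\mathbb{E}[h \mid f(a)] - \beta(B)$ are the projections of $h$ onto pairwise orthogonal subspaces, and their squared norms sum up to at most
$\mathbb{E}[h^2] \leq 1$. Thus $\gamma(B_{j+1})$ has variance at most $1/(K-r)$, and it exceeds $\beta(B_j) + \delta$ with probability at most $1/((K-r)\delta^2)$. Summing over $j$ gives at most $\theta/\delta^2 = 1/10$.

With probability at least $3/5$, none of these events occurs, and then $B_r$ is good.
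\end{proof}

\subsection{Consistency of the ordering problem} \label{sec-consistency}

Let $\varepsilon = \delta/200$, and fix a schedule $U_0, \ldots, U_T$ with $|U_t| \leq \varepsilon N$ for all $t$. Let $D_t$ be the union, over all clouds $Q$, of the closure of $U_t \cap Q$ in the expander on $Q$. By Lemma~\ref{lemma-closure},
$$
U_t \subseteq D_t \quad \text{ and } \quad |D_t| \leq 40\, |U_t| \leq \delta N/5 .
$$
A block is {\em good at time $t$} if it is good for $D_t$. By Lemma~\ref{lemma-good}, there is a good leaf at every time.

We label the stays greedily. Initially, each stay of $v$ gets the largest label from $R_v$. Suppose that a stay of $v$ has a label other than $-\infty$ and contains a time $t$ with $\Gamma[v] \subseteq U_t$ at which the constraint at $v$ fails. Then we
replace its label by the next smaller element of $R_v \cup \{-\infty\}$. We repeat this as long as possible. It remains to show that no stay ends up with $-\infty$. From now on, ``label'' means the final label.

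For times $s \leq t$ and a sequence $\rho$, let $S(s,t,\rho)$ be the set of vertices that have a stay which meets $[s,t]$ and whose label is smaller than $\rho$. This set grows with $\rho$ and with the interval. Moreover,
$S(s,t,\rho) = S(s,\tau,\rho) \cup S(\tau,t,\rho)$ for $s \leq \tau \leq t$, and $S(t,t,\rho) \subseteq U_t$.

\begin{lemma} \label{lemma-path}
Let $v_0, \ldots, v_k$ be a path in $G$ that avoids $U_s \cup U_t$, and let $\rho_0 < \cdots < \rho_k$ with $\rho_i \in R_{v_i}$. If $v_0 \in S(s,t,\rho_0)$, then $v_k \in S(s,t,\rho_k)$.
\end{lemma}

\begin{proof}
It suffices to consider $k = 1$. Take a stay of $v_0$ that witnesses $v_0 \in S(s,t,\rho_0)$. It contains neither $s$ nor $t$, so it lies inside $[s,t]$. At some point its label was lowered from $\rho_0$. This was due to a time $\tau$ in this stay at which $v_1 \in U_\tau$ had a label of at most
$\rho_0$. Labels only decrease, so the stay of $v_1$ that contains $\tau$ witnesses $v_1 \in S(s,t,\rho_1)$.
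\end{proof}

The next lemma says that, at the price of a slightly larger $\rho$, these sets spread within a good block, into a good child, and back.

\begin{lemma} \label{lemma-spread}
Let $B'$ be a child of $B$, let $s \leq t$, and write $S_i = S(s,t,\lab{B'}{i})$. Let $-I \leq i \leq I - 3M$.
\begin{enumerate}[(i)]
\item If $B$ is good at $s$ and $t$, and $\mu_B(S_i) \geq 0.09$, then $\mu_B(S_{i+3M}) \geq 0.9$.
\item If $B'$ is good at $s$ and $t$, then $\mu_{B'}(S_{i+2M}) \geq \mu_B(S_i) - 0.01$ and $\mu_B(S_{i+2M}) \geq \mu_{B'}(S_i) - 0.01$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D = D_s \cup D_t$. Suppose that $u, v \in V(B) \setminus D$ lie in a common cloud. By Lemma~\ref{lemma-closure}, they are connected within this cloud by a path of length less than $M$ that avoids $U_s \cup U_t$. All vertices of the cloud have their polynomial in $P(B)$.
By (L1) and Lemma~\ref{lemma-path} we obtain, for $-I \leq i' \leq I - M$,
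\begin{equation} \label{eq-cloud}
u \in S_{i'} \ \Longrightarrow \ v \in S_{i'+M} .
\end{equation}
For (i), consider the four vertices that are visited by the three steps from Lemma~\ref{lemma-walks}(i), starting from $\mu_B$. Each is uniform in $V(B)$, so with probability at least $1 - 8\delta$ none of them is in $D$. In that case, if the first is in $S_i$, then the last is in $S_{i+3M}$
by \eqref{eq-cloud}. Now \eqref{eq-mixing} yields
$$
\mu_B(S_i) \cdot \big(1 - \mu_B(S_{i+3M})\big) \leq 8\delta + \theta < 0.009 ,
$$
which proves (i).

For (ii), consider the three vertices that are visited in Lemma~\ref{lemma-walks}(ii). They belong to $D$ with probability at most $2\delta$, $4\delta$, and $2\delta + \theta$, respectively. If none of them is in $D$, we can apply \eqref{eq-cloud} twice, in either direction. The first vertex has distribution
$\mu_{B'}$, and the distribution of the last one has distance at most $\theta$ from $\mu_B$. So the loss in both inequalities is at most $8\delta + 2\theta < 0.01$.
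\end{proof}

We now shrink a time interval until all leaves are bad throughout its interior.

\begin{lemma} \label{lemma-nested}
Let the block $B$ be good at the times $s < t$, and let $\mu_B(S(s,t,\lab{B}{0})) \geq 0.1$. Then there are times $s \leq s' < t' \leq t$ such that
\begin{itemize}
\item $B$ is good at $s'$ and $t'$,
\item $\mu_B(S(s',t',\lab{B}{K+1})) \geq 0.1$, and
\item all leaves in $V(B)$ are bad at all times strictly between $s'$ and $t'$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the height of $B$. The times at which $B$ is good cut $[s,t]$ into closed intervals, which we call {\em gaps}. In the interior of a gap, $B$ and all leaves below it are bad. So we are done if some gap $[s',t']$ has the second property. If $B$ is a leaf, there is such a gap, since
$\mu_B$ takes only the values $0$ and $1$ and the gaps cover $[s,t]$. Hence we may assume that $B$ is not a leaf and that
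\begin{equation} \label{eq-gaps}
\mu_B(S(s',t',\lab{B}{K+1})) < 0.1 \quad \text{ for every gap } [s',t'] .
\end{equation}
Let $B_1 < \cdots < B_k$ be the children of $B$. Put $\rho_0 = \lab{B}{0}$ and $\rho_i = \lab{B_i}{K+1+5M}$. We construct intervals $[s,t] = [s_0,t_0] \supseteq [s_1,t_1] \supseteq \cdots \supseteq [s_k,t_k]$ with $s_i < t_i$ such that
\begin{enumerate}[(1)]
\item $B$ is good at $s_i$ and $t_i$,
\item $\mu_B(S(s_i,t_i,\rho_i)) \geq 0.1$, and
\item for $i \geq 1$, all leaves in $V(B_i)$ are bad at all times strictly between $s_i$ and $t_i$.
\end{enumerate}
Since $\rho_k < \lab{B}{K+1}$ by (L2), the last interval then proves the lemma.

Assume that $[s_{i-1},t_{i-1}]$ has been constructed, and let $\rho = \lab{B_i}{-2M}$. By (L2) we have $\rho_{i-1} < \lab{B_i}{-5M}$. Therefore Lemma~\ref{lemma-spread}(i) gives
$$
\mu_B(S(s_{i-1},t_{i-1},\rho)) \geq 0.9 .
$$
Among the times in $[s_{i-1},t_{i-1}]$ at which $B$ is good, let $\sigma$ be the first one with $\mu_B(S(s_{i-1},\sigma,\rho)) \geq 0.1$, and let $\tau$ be the last one with $\mu_B(S(\tau,t_{i-1},\rho)) \geq 0.1$. We have $s_{i-1} < \sigma$, since
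$\mu_B(U_{s_{i-1}}) \leq \delta$, and likewise $\tau < t_{i-1}$. By \eqref{eq-gaps} and the choice of $\sigma$ and $\tau$, both measures are less than $0.2$. It follows that $\sigma < \tau$ and
$$
\mu_B(S(\sigma,\tau,\rho)) \geq 0.5 .
$$
If $B_i$ is bad at all times of $[s_{i-1},\sigma]$, or at all times of $[\tau,t_{i-1}]$, we take that interval as $[s_i,t_i]$. It satisfies (1)--(3), because $\rho < \rho_i$.

Otherwise, $B_i$ is good at some $s'' \in [s_{i-1},\sigma]$ and at some $t'' \in [\tau,t_{i-1}]$. Lemma~\ref{lemma-spread}(ii) yields $\mu_{B_i}(S(s'',t'',\lab{B_i}{0})) \geq 0.49$. Let $[s_i,t_i]$ be the interval that the induction hypothesis provides for $B_i$ and $[s'',t'']$.
Then (3) holds. The block $B_i$ is good at $s_i$ and $t_i$, so (1) holds too. Finally, $\mu_{B_i}(S(s_i,t_i,\lab{B_i}{K+1})) \geq 0.1$. By Lemma~\ref{lemma-spread}(ii) we get $\mu_B(S(s_i,t_i,\lab{B_i}{K+1+2M})) \geq 0.09$, and Lemma~\ref{lemma-spread}(i) gives (2).
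\end{proof}

\begin{theorem} \label{thm-ordering}
The ordering problem from Section~\ref{sec-graph} is $\varepsilon N$-consistent.
\end{theorem}

\begin{proof}
Assume that some stay of a vertex $v$ has the label $-\infty$. Then $v \in S(0,T,(-I))$. Recall that $U_0 = U_T = \emptyset$, that $G$ has diameter at most $I$, and that the labels $(-I), \ldots, (0)$ belong to every list. Lemma~\ref{lemma-path} shows that
$S(0,T,(0)) = V$. The root is good at $0$ and $T$, so we can apply Lemma~\ref{lemma-nested} to the root and obtain times $s' < t'$. The set $S(s',t',(K+1))$ has at least $N/10$ elements, which is more than $|U_{s'} \cup U_{t'}|$. Hence there is a time strictly between
$s'$ and $t'$. At this time all leaves are bad, which contradicts Lemma~\ref{lemma-good}.
\end{proof}

\section{From labels to clauses} \label{sec-clauses}

In this section we translate the ordering problem from Section~\ref{sec-graph} into a 3-CNF formula $F$ and analyze $F^\oplus$.

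\subsection{The formula} \label{sec-formula}

For every vertex $v$ we take a tuple $x_v$ of $O(r^2)$ Boolean variables. It is meant to hold the description of a label from $R_v$, encoded with the code from \cite{Spi96}. We {\em decode} an arbitrary value of $x_v$ to the label with the nearest codeword, breaking ties in a fixed way.
Let $C_v$ be a circuit that checks that every $x_u$ with $u \in \Gamma[v]$ is the codeword of a label, and that these labels satisfy the constraint at $v$. By Lemma~\ref{lemma-circuit}, size $r^2 \cdot \polylog(r)$ is enough.

We apply Theorem~\ref{thm-tester} to $C_v$ and call the auxiliary variables $y_v$. Let $m = r^2 \cdot \polylog(r)$ be a common upper bound for the lengths of the resulting lists, with $m \geq r^2$. We repeat each list until it has between $m$ and $2m$ entries. These are the {\em main tests of $v$}.
If the decoded labels violate the constraint at $v$, then the input of $C_v$ differs from every accepted input in at least half the minimum distance of the code. Hence at least $\eta m$ main tests of $v$ are violated, for some constant $\eta > 0$.

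Next, we replace every occurrence of a variable in a main test by a new variable, called a {\em clone}. The clones of the variables in $x_v$ and $y_v$ are {\em owned} by $v$. On the clones of each such variable we put the expander, and for each edge between distinct clones we add a test for their equality. These are further
tests of $v$. An assignment to the clones owned by $v$ determines a label of $v$: take the majority value for every variable of $x_v$ (or $0$ if it has no clones) and decode.

\begin{lemma} \label{lemma-tests}
There are constants $c \geq 1$ and $\kappa > 0$ such that the following holds for every $v$.
\begin{enumerate}[(i)]
\item The vertex $v$ has at most $cm$ tests and owns at most $cm$ clones. Each test reads at most $c$ clones, and each clone is read by at most $c$ tests. The tests of $v$ read only clones of $y_v$ and of the $x_u$ with $u \in \Gamma[v]$.
\item If labels for $\Gamma[v]$ satisfy the constraint at $v$, then there are \emph{honest} values for these clones that satisfy all tests of $v$. The honest values for $x_u$ depend only on $u$ and its label, and those for $y_v$ only on $v$ and the labels of $\Gamma[v]$.
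\item If an assignment to the clones violates at most $\kappa m$ tests of each $u \in \Gamma[v]$, then the labels that it determines satisfy the constraint at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) holds because $G$ and the expanders have bounded degree. For (ii), we give all clones of a variable the same value, taken from the codewords or from a fixed satisfying choice of $y_v$.

For (iii), let $\kappa = \eta/(\Delta+3)$. Since $0.45\,d \geq 1$, the number of clones of a variable that differ from the majority is at most the number of its violated equality tests. So at most $(\Delta+1)\kappa m$ clones owned by vertices of $\Gamma[v]$ differ from their majority. Each of them occurs in one main test.
Hence the majority values violate at most $(\Delta+2)\kappa m < \eta m$ of the original main tests of $v$.
\end{proof}

Let $k = \lfloor \kappa m \rfloor$. For every $v$ we take the bipartite graph from Lemma~\ref{lemma-matching}, with the tests of $v$ on the left and $k$ {\em holes} on the right. For each of its edges $(\varphi,h)$ we introduce a variable $q_{\varphi,h}$, meaning that the test $\varphi$ is excused by the hole $h$.
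The {\em clauses of $v$} express the conditions
\begin{eqnarray}
\varphi \vee \bigvee_h q_{\varphi,h} && \text{for every test } \varphi \text{ of } v, \label{eq-excuse} \\
\neg q_{\varphi,h} \vee \neg q_{\varphi',h} && \text{for all distinct tests } \varphi, \varphi' \text{ adjacent to a hole } h \text{ of } v. \label{eq-hole}
\end{eqnarray}
Condition \eqref{eq-excuse} involves a constant number of variables. We write it as a 3-CNF of constant size with additional variables, which can be set so as to satisfy this 3-CNF exactly if \eqref{eq-excuse} holds. These variables and the $q_{\varphi,h}$ are the {\em private variables} of $\varphi$.

The formula $F$ consists of the clauses of all vertices. It has size $O(Nm)$ and can be constructed in time polynomial in $N$. Note that an assignment that satisfies the clauses of $v$ violates at most $\kappa m$ tests of $v$.

\subsection{Length and width} \label{sec-length}

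\begin{lemma} \label{lemma-short}
The formula $F^\oplus$ has a refutation of length $N \cdot 2^{O(m)}$ and width $O(m)$.
\end{lemma}

\begin{proof}
Let $Z_v$ be the set of variables of $F^\oplus$ that stem from clones owned by $v$ or from private variables of tests of $v$. We have $|Z_v| \in O(m)$, and every assignment to $Z_v$ determines a label of $v$. For $\rho \in R_v$ let $\mc A(v,\rho)$ contain, for every assignment to $Z_v$ that determines $\rho$, the clause
over $Z_v$ that excludes exactly this assignment.

We derive the sets $\mc A(v,\rho)$ in decreasing order of $\rho$. By Lemma~\ref{lemma-tests}(iii), the substituted clauses of the vertices in $\Gamma[v]$ imply the constraint at $v$. Together with the sets $\mc A(u,\rho')$ for all neighbors $u$ of $v$ and all $\rho' > \rho$ from $R_u$, they therefore imply every clause of $\mc A(v,\rho)$.
All these clauses only use variables from sets $Z_u$, where $u$ has distance at most two from $v$. Thus each clause of $\mc A(v,\rho)$ can be derived in length $2^{O(m)}$ and width $O(m)$.

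Altogether we derive $2^{|Z_v|}$ clauses for each $v$. For any single $v$, they exclude all assignments to $Z_v$, and the empty clause follows in $2^{O(m)}$ further steps.
\end{proof}

\subsection{Space} \label{sec-space}

\begin{lemma} \label{lemma-consistent}
There is a constant $\varepsilon' > 0$ such that $F$ is $\varepsilon' N m$-consistent.
\end{lemma}

\begin{proof}
Put $\kappa' = \kappa/(32(\Delta+1)^2c^2)$ and $\varepsilon' = \varepsilon\kappa'/((\Delta+1)c)$. Let $W_0, \ldots, W_T$ be sets of at most $\varepsilon' N m$ variables. We may assume that $W_0 = W_T = \emptyset$.

The {\em variables of a test} are the clones that it reads and its private variables. A test is {\em present} at time $t$ if one of its variables is in $W_t$. At most $c|W_t|$ tests are present at time $t$. Let $W'_t \supseteq W_t$ be the set of all their variables.
A vertex is {\em busy} at time $t$ if more than $\kappa' m$ of its tests are present. Let $U_t$ be the union of the sets $\Gamma[v]$ over all busy vertices $v$. Then
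$$
|U_t| \leq (\Delta+1) \cdot \frac{c\,|W_t|}{\kappa' m} \leq \varepsilon N .
$$
We label the stays of this schedule according to Theorem~\ref{thm-ordering}. With Lemma~\ref{lemma-tests}(ii), the labels give an honest value to the clones of $x_u$ at all times with $u \in U_t$, and to the clones of $y_v$ at all times with $\Gamma[v] \subseteq U_t$. At other times the honest value is undefined.
It is constant on every interval on which it is defined.

A {\em run} of a clone is a maximal interval of times $t$ at which it belongs to $W'_t$. If the honest value is defined throughout a run, the clone gets this value for the whole run. Otherwise it gets the value $0$ for the whole run. In this way every present test is satisfied or violated, and this does not change as long as the test remains present.

\medskip
\noindent
{\em Claim.} At every time $t$, at most $k/8$ present tests of a vertex $v$ are violated.

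\medskip
\noindent
Since $r$ is large, we have $k \geq \kappa m/2$. So the claim is clear if $v$ is not busy. If $v$ is busy, then $\Gamma[v] \subseteq U_t$, and the honest values at time $t$ satisfy all tests of $v$. Hence each violated present test of $v$ reads a clone $z$ whose current run contains a time at which the honest value of $z$ is undefined.

At that time, some $u \in \Gamma[v]$ is not in the set of the schedule, and if $z$ is not a clone of $y_v$, we can take for $u$ the owner of $z$. It follows that the run of $z$ contains a time $\tau$ that immediately precedes or follows the current stay of $u$. So some test that reads $z$ is present at time $\tau$. In both cases, this test belongs to a vertex of $\Gamma[u]$.
Since $u \notin U_\tau$, no vertex of $\Gamma[u]$ is busy at time $\tau$. Thus, for each of the at most $2(\Delta+1)$ pairs $(u,\tau)$, there are at most $(\Delta+1)\kappa' m \cdot c$ possible clones $z$. Each is read by at most $c$ tests. The number of violated present tests of $v$ is therefore at most
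$$
2(\Delta+1)^2 c^2 \kappa' m = \frac{\kappa m}{16} \leq \frac{k}{8} .
$$

\medskip
\noindent
By the claim and Lemma~\ref{lemma-matching}, we can play the matching game for every $v$ with its violated present tests. In each time step we first let the tests depart that are no longer present, and then let the new ones arrive. For a present test $\varphi$ we set $q_{\varphi,h} = 1$ if $\varphi$ is matched to $h$, and $q_{\varphi,h} = 0$ otherwise.
Then \eqref{eq-excuse} holds for $\varphi$. We set its remaining private variables so that the corresponding 3-CNF is satisfied, and keep these values while $\varphi$ is present.

Let $\alpha_t$ be the restriction of the resulting assignment to $W_t$. By construction, $\alpha_t$ and $\alpha_{t+1}$ agree on $W_t \cap W_{t+1}$. Finally, consider a clause of $F$ whose variables all belong to $W_t$. If it comes from \eqref{eq-excuse}, then $\varphi$ is present and the clause is satisfied.
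If it is of the form \eqref{eq-hole}, then both tests are present, and at most one of them is matched to $h$.
\end{proof}

Putting the pieces together, we obtain our main result.

\begin{theorem} \label{thm-main}
There is a polynomial time constructible family of 6-CNF formulas of unbounded size such that, if $n$ denotes the size and $w = (\log n)^{2/3} (\log\log n)^{O(1)}$, the following holds:
\begin{itemize}
\item Every formula has a resolution refutation of width $O(w)$ and length $n \cdot 2^{O(w)} = n^{1+o(1)}$.
\item Every resolution refutation has clause space $\Omega(n)$.
\end{itemize}
\end{theorem}

\begin{proof}
We take the formulas $F^\oplus$ for all large $r$. They have size $n \in O(Nm)$. By Lemma~\ref{lemma-short} they are unsatisfiable, and by Lemmas~\ref{lemma-consistent} and \ref{lemma-xor} they need space $\Omega(Nm)$. Since space $O(n)$ always suffices, we get $n \in \Theta(Nm)$.
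Hence $\log n \in \Theta(r^3)$ and $m = r^2 \cdot \polylog(r) = (\log n)^{2/3} (\log\log n)^{O(1)}$. The first statement now follows from Lemma~\ref{lemma-short}.
\end{proof}

The proof of Lemma~\ref{lemma-xor} uses only the soundness of the inference rules. So the lower bound remains true if any clause that is implied by the current memory may be added in one step.

A refutation is {\em tree-like} if every derived clause is used at most once, and its {\em depth} is the length of a longest chain of inferences. A tree-like refutation of length $L$ can be carried out in space $\log L + O(1)$ \cite{ET01}, and a refutation of depth $h$ unfolds into a tree-like one of length less than $2^{h+1}$. This gives:

\begin{corollary} \label{cor-tree}
For the formulas from Theorem~\ref{thm-main}, every tree-like refutation has length $2^{\Omega(n)}$, and every refutation has depth $\Omega(n)$.
\end{corollary}

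\section{Future work}

The width of our refutations is $o(\log n)$, but it is not constant. We do not know whether a formula of size $n$ that is refutable in constant width can need space $\Omega(n)$. Our approach does not seem to give this, because it relies on the fact that a small part of the variables of a vertex reveals nothing about its label.

There also remains a gap for the length. Space $\Omega(n)$ forces length $\Omega(n \log n)$, whereas our refutations are longer by a factor $2^{(\log n)^{2/3+o(1)}}$. It would be interesting to know whether length $O(n \log n)$ is possible. Finally, one may ask whether our formulas also need linear monomial space in polynomial calculus.

\end{document}
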